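\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\G{\Gamma}\def\La{\Lambda}\def\la{\lambda}\def\e{\varepsilon}
\def\om{\omega}\def\De{\Delta}\def\p{\partial}
\def\M{\mathcal M}\def\ZZ{\mathcal Z}\def\E{\mathcal E}\def\LL{\mathcal L}
\def\tr{\operatorname{tr}}\def\res{\operatorname{res}}
\def\diag{\operatorname{diag}}\def\dist{\operatorname{dist}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}
\title{The Lyapunov spectrum of difference equations\\ with elliptic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The distribution of the growth exponents of linear difference equations on an
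elliptic curve is computed exactly. On the space of generic equations of rank $r$
with prescribed singularities, the set where the Lyapunov exponents satisfy
$\la_k-\la_{k+1}\le R_k$ has symplectic volume $\prod_k R_k^{g_k}/g_k!$. Here $g_k$
is the number of poles of the $k\times k$ minors of the coefficient matrix. The answer
is the same for every curve and every step with dense orbits. In particular, almost
every equation has simple Lyapunov spectrum. The proof uses Krichever's change of
periods as an exact renormalization of a two-frequency cocycle.
\end{abstract}

\section{Introduction}

The classical theory of linear difference equations with rational coefficients
has two parts \cite{bi}. Formal solutions at infinity describe the growth of actual
solutions, and the connection matrix classifies the equations. Transformations
preserving the connection matrix lead to discrete Painlev\'e equations \cite{bor}.

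Krichever \cite{kr} extended the second part of the theory to equations
\begin{equation}\label{eq}
\Psi(z+h)=A(z)\Psi(z),
\end{equation}
where $A$ is a meromorphic endomorphism of a flat rank $r$ bundle on an elliptic
curve $\G=\C/\La_0$. He found that the connection matrix is the coefficient of an
equation of the same kind on another curve. He also constructed isomonodromy
transformations that change the periods. For symmetric equations Rains \cite{ra}
turned the exchange of a period and the step into an equivalence of categories.
Equations (\ref{eq}) have also been related to monopoles on a three-dimensional
torus \cite{ch,mo}.

The first part of the theory does not carry over in this way, because an elliptic
curve has no point at infinity. Suppose that
\begin{equation}\label{dense}
\La=\La_0+\Z h\quad\mbox{is dense in }\C .
\end{equation}
Then (\ref{eq}) is a quasi-periodic cocycle with \emph{two} frequencies. By the
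Oseledets theorem \cite{os}, for almost every $z$ it has a basis of solutions on
$z+h\Z$ growing like $e^{N\la_k+o(N)}$, with $\la_1\ge\dots\ge\la_r$. These Lyapunov
exponents take the place of Birkhoff's formal exponents, but they cannot be read
off from $A$.

For cocycles with several frequencies even the inequality $\la_k>\la_{k+1}$ is
difficult. It is known at large coupling \cite{he,bou,dk}. Positive exponents are
known to be dense for real unimodular and symplectic cocycles \cite{av,xu}. The
Herman--Avila--Bochi formula \cite{he,avb} gives the mean of the top exponent over a
circle of $SL_2(\R)$ cocycles. We know of no earlier computation of the law of the
whole spectrum for a family of irreducible multi-frequency cocycles.

The purpose of this paper is to compute that law for equations (\ref{eq}). Fix the
positions and the types of the singularities of $A$, and fix $\det A$. Let $g_k$ be
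the degree of the divisor that bounds the poles of the $k\times k$ minors. Generic
equations with these data form a symplectic space $\M$ of complex dimension
$2g$, where $g=g_1+\dots+g_{r-1}$. Let $m$ be its Liouville measure, normalized as in
(\ref{m}) below. We prove (Theorem \ref{main}) that
\begin{equation}\label{law}
m\{A\in\M:\ \la_k-\la_{k+1}\le R_k,\ \ k=1,\dots,r-1\}
=\prod_{k=1}^{r-1}\frac{R_k^{g_k}}{g_k!}
\end{equation}
for \emph{all} $R_k\ge0$. Poles of any order are allowed, subject to the two mild
restrictions (\ref{hyp}). There is no large parameter, and no condition on $h$ except
(\ref{dense}). The right hand side depends neither on the curve, nor on the step,
nor on the positions of the singularities.

Two examples from \cite{kr} illustrate the formula. If $A$ has $n\ge2$ simple poles
with residues of rank one and $\det A=1$, then $g_k=n$. If $A$ has $n\ge2$ simple poles
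with invertible residues and $\det A$ has simple zeros, then $g_k=kn$. In both cases
almost every equation has $r$ distinct exponents, although equations with all gaps
smaller than any given positive number form a set of positive measure. Formula
(\ref{law}) has the shape of a Duistermaat--Heckman formula \cite{dh}, with the
Lyapunov spectrum in the role of the moment map.

The proof is a renormalization argument. In Section 2 we introduce coordinates on
$\M$. They are an elliptic version of the Gauss decomposition coordinates of
\cite{gklo}. Symplectic structures on such spaces were studied in \cite{hm,ra}.

In Section 3 we attach to a new basis of $\La$ a transformation of (\ref{eq}) into an
equation on a new curve. The idea is Krichever's, and we use the three-dimensional
language of \cite{ch,mo}, which Mochizuki attributes to Kontsevich and Soibelman. If the
area of the curve is divided by $\kappa$, then the exponents are multiplied by $\kappa$
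and the measure by $\kappa^g$. For one frequency, renormalization by monodromy matrices
is due to Buslaev and Fedotov \cite{bf}, and was applied to Lyapunov exponents in
\cite{fk}.

In Section 4 we use Herman's subharmonicity argument to prove (\ref{law}) for large
$R$ with an error $O(|R|^{g-1})$, uniformly in the step. In Section 5 we let
$\kappa\to\infty$, and the error disappears. We also show that the exponents of an
individual equation can be recovered from its transforms.

\section{Elliptic difference equations with given singularities}

Let $\La_0=\Z\om_1+\Z\om_2$, $\Im(\om_2/\om_1)>0$. We denote the area of $\G$ by $S$
and the mean value over $\G$ by $\av{\,\cdot\,}$. Let $\theta$ be the odd theta function
with simple zeros on $\La_0$ and
\[
\theta(z+\om_1)=-\theta(z),\qquad
\theta(z+\om_2)=-e^{-\pi i(\om_2+2z)/\om_1}\theta(z).
\]
Sections of the line bundle $\LL_q$ are functions with multipliers $1$ and
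$e^{2\pi iq/\om_1}$ along $\om_1$ and $\om_2$. If $q\notin\La_0$, then $\LL_q$ has no
holomorphic sections, and
\[
\Phi(z;q)=\frac{\theta'(0)\,\theta(z-q)}{\theta(z)\,\theta(-q)}
\]
is its section with a single simple pole, of residue $1$.

For $q=(q_1,\dots,q_r)$, $r\ge2$, put $V_q=\bigoplus\LL_{q_i}$ and
$B=\diag(B_i)$, $B_i=e^{2\pi iq_i/\om_1}$. As in \cite{kr}, the coefficient of (\ref{eq}) is a
meromorphic matrix with
\[
A(z+\om_1)=A(z),\qquad A(z+\om_2)=BA(z)B^{-1}.
\]
The $q_i$ are among the parameters of the equation, but their sum $Q$ is fixed. Two
equations are \emph{equivalent} if they are related by $A\mapsto P(z+h)A(z)P(z)^{-1}$,
where $P$ is a holomorphic isomorphism of the bundles.

Let $u(z)$ be the real coordinate of $z$ along $\om_2$. The Euclidean length of
$|B|^{-u(z)}\psi$ defines a norm on $V_q$. The product $A_N(z)=A(z+(N-1)h)\cdots A(z)$ maps
the fibre at $z$ to the fibre at $z+Nh$, and the Lyapunov exponents are given by
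\begin{equation}\label{L}
L_k=\la_1+\dots+\la_k=\lim_{N\to\infty}N^{-1}\av{\log\|\wedge^kA_N\|}.
\end{equation}
By subadditivity the terms with $N=1,2,4,8,\dots$ decrease. Condition (\ref{dense}) is
assumed throughout.

\subsection{Generic equations}

Fix complex numbers $z_1,\dots,z_n$, distinct modulo $\La_0$, and integers
$\mu_{j1}\ge\dots\ge\mu_{jr}$. We consider matrices $A$ which are holomorphic and
invertible away from the points $z_j$ of $\G$, and near $z_j$ equal
$\diag((z-z_j)^{-\mu_{ji}})$ up to holomorphic invertible factors on the left and on the
right. Every $k\times k$ minor of $A$ then has divisor $\ge-D_k$, where
\[
D_k=\sum_j\nu_{jk}[z_j],\qquad \nu_{jk}=\mu_{j1}+\dots+\mu_{jk}.
\]
Put $g_k=\sum_j\nu_{jk}$ and $d_k=\sum_j\nu_{jk}z_j$. Since $\det A$ is elliptic, $g_r=0$ and
$d_r\in\La_0$. We assume that
\begin{equation}\label{hyp}
g_k\ge2\quad(1\le k<r),\qquad d_r=0 .
\end{equation}
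The second condition is automatic if $\det A$ is constant. If $\det A$ has a simple zero,
it is achieved by a choice of the representatives $z_j$.

Let $\De_I$ be the principal minor of $A$ with the set of indices $I$, and put
$\De_k=\De_{\{1,\dots,k\}}$, $\De_0=1$. These are elliptic functions. The determinant $\De_r$
is fixed. If $\De_k\not\equiv0$, then
\begin{equation}\label{De}
\De_k(z)=\rho_k\,\frac{\prod_{s=1}^{g_k}\theta(z-w_{ks})}{\prod_j\theta(z-z_j)^{\nu_{jk}}},
\qquad\sum_sw_{ks}=d_k,\quad\rho_k\in\C^*.
\end{equation}
We call $A$ \emph{generic} if the $q_i$ are distinct on $\G$, no $\De_k$ vanishes identically,
and all the points $w_{ks}$, $z_j$ are distinct on $\G$. Let $\M$ be the set of equivalence
classes of generic equations.

A generic matrix has a Gauss decomposition
\begin{equation}\label{gauss}
A=N_-HN_+,\qquad H=\diag(\De_k/\De_{k-1}),
\end{equation}
where $N_-$ and $N_+$ are lower and upper unipotent. Put
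$y_{ks}=\res_{w_{ks}}N_+^{k,k+1}$.

\begin{lem}\label{chart}
The numbers $y_{ks}$ are non-zero. For any $q$, $w$ satisfying the genericity conditions
and any non-zero $\rho_k$, $y_{ks}$ there is exactly one matrix $A$ with these data. It is
given by (\ref{De}), (\ref{gauss}) and, for $k<l$, by
\begin{equation}\label{N}
\begin{split}
N_+^{kl}(z)&=\sum_sy_{ks}\,N_+^{k+1,l}(w_{ks})\,\Phi(z-w_{ks};q_k-q_l),\\
N_-^{lk}(z)&=\sum_s\tilde y_{ks}\,N_-^{l,k+1}(w_{ks})\,\Phi(z-w_{ks};q_l-q_k),
\end{split}
\end{equation}
where
\begin{equation}\label{yy}
y_{ks}\tilde y_{ks}=-\frac{\De_{k-1}\De_{k+1}}{(\p_z\De_k)^2}\,(w_{ks}).
\end{equation}
\end{lem}

\begin{proof}
The entries of $N_\pm$ are ratios of $k\times k$ minors to $\De_k$. They are therefore
holomorphic away from the points $w_{ks}$, and in particular at $z_j$. At $w=w_{ks}$ the
minors $\De_l$, $l\ne k$, do not vanish. So near $w$ there is a holomorphic block Gauss
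decomposition
\begin{equation}\label{block}
A=U_-MU_+ ,
\end{equation}
in which $M$ is diagonal except for one block
$\left(\begin{smallmatrix}a&b\\c&e\end{smallmatrix}\right)$ in the rows $k$, $k+1$. The function
$a=\De_k/\De_{k-1}$ has a simple zero at $w$, and $ae-bc=\De_{k+1}/\De_{k-1}$. Hence
$b(w)c(w)\neq0$. Let $E$ be the matrix unit at the position $(k,k+1)$. Then
$N_+=(1+\frac baE)U_+$ and $N_-=U_-(1+\frac caE^T)$. Consequently
\begin{equation}\label{loc}
\Big(1-\frac{yE}{z-w}\Big)N_+\quad\mbox{and}\quad N_-\Big(1-\frac{\tilde yE^T}{z-w}\Big)
\quad\mbox{are holomorphic at }w,
\end{equation}
where $y=b(w)/a'(w)$ and $\tilde y=c(w)/a'(w)$ satisfy (\ref{yy}). Conditions (\ref{loc})
prescribe the polar parts of the $k$-th row of $N_+$ and of the $k$-th column of $N_-$.
They are equivalent to (\ref{N}).

Conversely, define $A$ by these formulas. At $z_j$ the factors $N_\pm$ are holomorphic and
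$H$ has the required singularity. At $w$ the only entry of
\[
\Big(1+\frac{\tilde yE^T}{z-w}\Big)H\Big(1+\frac{yE}{z-w}\Big)
\]
which can have a pole is the entry $(k+1,k+1)$. The pole is simple, and its residue is zero
by (\ref{yy}). So $A$ is holomorphic at $w$, and it is invertible there since
$\det A=\De_r$.
\end{proof}

Conjugation by a constant diagonal matrix multiplies all $y_{ks}$ with the same $k$ by a
common factor. We use it to make $y_{kg_k}=1$. The remaining data $(q,w,\rho,y)$ form a
connected complex manifold $\ZZ$ of dimension $2g$. Let $\ZZ_0$ be the part of $\ZZ$ where
$q_i$ $(i<r)$ and $w_{ks}$ $(s<g_k)$ lie in a fixed period parallelogram. On $\ZZ_0$ put
\begin{equation}\label{m}
dm=\frac{r}{r!\prod g_k!}\ \prod_{k<r}\Big(\frac{d^2q_k}{S}\,\frac{d^2\log\rho_k}{2\pi}
\prod_{s<g_k}\frac{d^2w_{ks}}{S}\,\frac{d^2\log y_{ks}}{2\pi}\Big),
\end{equation}
where $d^2$ is the area element. The image of this measure on $\M$ is also denoted by $m$.
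Other choices of the representatives $q_i$, $w_{ks}$ multiply $\rho$ and $y$ by functions
of $(q,w)$, and do not change $m$.

\subsection{Change of the ordering}

Let $\tilde\De_k$ be the principal minor with indices $1,\dots,k-1,k+1$, and put
$n_+=N_+^{k,k+1}$, $n_-=N_-^{k+1,k}$. In the notation of (\ref{block}) we have
$\tilde\De_k/\De_k=e/a$. Therefore
\begin{equation}\label{DJ}
\frac{\tilde\De_k}{\De_k}=n_+n_-+\frac{\De_{k-1}\De_{k+1}}{\De_k^2}.
\end{equation}

\begin{lem}\label{perm}
Almost every generic equation remains generic after any permutation of the summands of
$V_q$. Thus the map $\ZZ_0\to\M$ is almost everywhere $r!\prod g_k!$ to one.
\end{lem}

\begin{proof}
It is enough to find one point of $\ZZ$ which remains generic after the transposition
$(k,k+1)$. The transposition is then defined outside a proper analytic subset. It is
locally biholomorphic, being an involution, so such maps can be composed almost everywhere.

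The transposition replaces $\De_k$ by $\tilde\De_k$ and keeps the other $\De_l$. Fix $q$ and
these $\De_l$. Since $g_k\ge2$, there is a section $f$ of $\LL_{q_k-q_{k+1}}$ with divisor
$\sum_{s=1}^{g_k}[\zeta_s]-D_k$, where the $\zeta_s$ are distinct from each other, from the $z_j$,
and from the $w_{ls}$ with $l\ne k$. This line bundle is non-trivial, so the values at
$\zeta_s$ are coordinates on the space of elliptic functions with divisor $\ge-D_k$. The
equations
\[
\De(\zeta_s)\tilde\De(\zeta_s)=\De_{k-1}(\zeta_s)\De_{k+1}(\zeta_s)
\]
define a birational involution $\De\mapsto\tilde\De$ of that space. Choose $\De$ so that the
zeros of both $\De$ and $\tilde\De$ satisfy the genericity conditions. Take $\De_k=\De$ and
$y_{ks}=\res_{w_{ks}}(f/\De)$. Then $n_+=f/\De$, and (\ref{DJ}) at the points $\zeta_s$ gives
$\tilde\De_k=\tilde\De$.
\end{proof}

\section{Transformations changing the periods}

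Let $\La$ act on $\C\times\R$ so that $\La_0$ shifts only $z$, while $h$ sends $(z,t)$ to
$(z+h,t-1)$. The quotient $Y$ is a three-dimensional torus. The vertical lines
$z={\rm const}$ are dense in it. By a \emph{bundle} on an open part of $Y$ we mean a
vector bundle whose transition functions are holomorphic in $z$ and locally independent of
$t$. It has a parallel transport along vertical lines, and an operator
$\nabla=d\bar z\,\p_{\bar z}+dt\,\p_t$ with $\nabla^2=0$.

Equation (\ref{eq}) defines a bundle $\E$ on the complement of the points $p_j=(z_j,0)$. It
is obtained from the pull-back of $V_q$ to $\G\times[-1,0]$ by gluing $(z,0,\psi)$ to
$(z+h,-1,A(z)\psi)$. Two equations are equivalent exactly when their bundles are isomorphic.

\subsection{The symplectic form}

We use a variant of the Atiyah--Bott form \cite{ab}. Let $\E_b$ be a smooth family of such
bundles. Choose smooth isomorphisms $W_b:\E_0\to\E_b$, $W_0=1$, which commute with $\nabla$
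near the points $p_j$. For a real tangent vector $\xi$ at $b=0$ the form
$\alpha_\xi=\p_\xi(W_b^{-1}\nabla W_b)$ is $\nabla$-closed and vanishes near the $p_j$. Put
\[
\Omega(\xi,\eta)=\int_Y\tr(\alpha_\xi\wedge\alpha_\eta)\wedge dz .
\]
Another choice of $W_b$ changes $\alpha_\xi$ and $\alpha_\eta$ by $\nabla$-exact forms. Change
them one at a time. The other factor is closed and vanishes near the $p_j$, so by the Stokes
formula the integral stays the same. Thus $\Omega$ depends only on the family of bundles.

\begin{lem}\label{symp}
On $\ZZ$ we have
\[
\Omega=2\pi i\sum_{k<r}\Big(\pm d\log\rho_k\wedge d(q_k-q_{k+1})
+\sum_{s<g_k}\pm d\log y_{ks}\wedge dw_{ks}\Big)+\Omega_0 ,
\]
where $\Omega_0$ contains only the differentials of $q$, $w$ and of their conjugates. Hence
\begin{equation}\label{vol}
dm=c_0\,S^{-g}\,|\Omega^g\wedge\bar\Omega^g|,
\end{equation}
with $c_0$ depending only on $r$ and the $g_k$.
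\end{lem}

\begin{proof}
We can regard $W_b$ as a matrix function on $\C\times[-1,0]$, independent of $t$ near the ends,
which intertwines the multipliers and satisfies
\[
W_b(z+h,-1)A_0(z)=A_b(z)W_b(z,0).
\]
Such a function exists. Indeed, by (\ref{gauss}), near $z_j$ we have $A_b=P_bA_0\hat P_b^{-1}$
with holomorphic $P_b$, $\hat P_b$ equal to $1$ at $b=0$. Put $W_b(z,0)=\hat P_b$ near $z_j$
and extend smoothly over $\G$. Then define $W_b$ at $t=-1$ by the gluing condition and
interpolate in $t$.

Put $X_\eta=\p_\eta W$, so that $\alpha_\eta=\nabla X_\eta$. Write $X^0(z)=X_\eta(z,0)$ and
$X^1(z)=X_\eta(z+h,-1)$. These functions have period $\om_1$, are holomorphic near $z_j$,
and satisfy
\begin{equation}\label{X}
X^1A-AX^0=\p_\eta A,\qquad X^i(z+\om_2)=BX^i(z)B^{-1}+\p_\eta B\,B^{-1}.
\end{equation}
In particular $\bar\p X^1=A\,\bar\p X^0A^{-1}$. If $\xi$ does not move $q$, then $X_\xi$ is an
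endomorphism of $V_q$, and the Stokes formula on $\G\times[-1,0]$ gives
\begin{equation}\label{st}
\Omega(\xi,\eta)=\pm\int_\G\tr\big(A^{-1}\p_\xi A\ \bar\p X^0\big)\wedge dz .
\end{equation}

Let $\xi$ vary only $\log\rho_k$, with complex velocity $\tau$. Then $\p_\xi A=\tau\phi A$, where
$\phi$ is diagonal with entries $1$, $-1$ at the places $k$, $k+1$. The integrand in
(\ref{st}) is $\tau\,\bar\p\tr(\phi X^1)\wedge dz$. By (\ref{X}) the function $\tr(\phi X^1)$
increases by $2\pi i\,\p_\eta(q_k-q_{k+1})/\om_1$ along $\om_2$. So
$\Omega(\xi,\eta)=\pm2\pi i\tau\,\p_\eta(q_k-q_{k+1})$.

Let $\xi$ vary only $\log y$, $y=y_{ks}$, with velocity $\tau$. Then
\[
\p_\xi A=K_-A+AK_+,\qquad K_+=N_+^{-1}\p_\xi N_+,\quad K_-=\p_\xi N_-\,N_-^{-1}.
\]
By (\ref{loc}) the matrices $K_\pm$ have a single simple pole, at $w=w_{ks}$. Let $J_\pm$ be
their residues. Then $J_+=\tau y\,U_+^{-1}EU_+$ and $J_-A+AJ_+=0$ at $w$, the latter because
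$\p_\xi A$ is holomorphic there. Since $K_\pm$ are strictly triangular, the function
$f=\tr(K_+X^0+K_-X^1)$ is single-valued on $\G$. The integrand in (\ref{st}) is
$\bar\p f\wedge dz$. The Cauchy--Green formula and (\ref{X}) give
\[
\Omega(\xi,\eta)=\pm2\pi i\,\tr(J_+X^0+J_-X^1)(w)=\mp2\pi i\,\tr(J_+A^{-1}\p_\eta A)(w).
\]
Substitute (\ref{block}). The variations of $U_\pm$ are strictly block triangular and do not
contribute. Since $a(w)=0$ and $y=b(w)/a'(w)$, the last trace equals
\[
\tau y\,(M^{-1}\p_\eta M)^{k+1,k}(w)=\tau y\,\frac{(\p_\eta a)(w)}{b(w)}=-\tau\,\p_\eta w .
\]
This proves the formula for $\Omega$. A top degree form must contain the differentials of all
the $\log\rho$, $\log y$ and their conjugates, and there are $2g$ of them. So $\Omega_0$ does not
contribute to $\Omega^g\wedge\bar\Omega^g$, and (\ref{vol}) follows.
\end{proof}

\subsection{Change of the basis}

Let $(\om_1',\om_2',h')$ be a basis of $\La$ with $\Im(\om_2'/\om_1')>0$. Let $\G'$ be the curve
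with periods $\om_1'$, $\om_2'$, and let $S'$ be its area. There is a real linear function $t'$ on
$\C\times\R$ which is invariant under $\om_1'$, $\om_2'$ and decreases by $1$ under $h'$. We choose
the sign of $h'$ so that $t'$ increases with $t$. Computing the volume of $Y$ in two ways, we get
\[
\p t'/\p t=1/\kappa,\qquad\kappa=S/S'.
\]

Choose $z_j'\in z_j+\La$ with $\sum_j\nu_{jr}z_j'=0$. The point with coordinates $z=z_j'$, $t'=0$
lies on the vertical line through $p_j$. Move all the $p_j$ to these points simultaneously, at
constant speeds, along their lines. Assume that they do not collide; this is always so if
$z_i-z_j\notin\La$ for $i\ne j$. The motion extends to an isotopy of $Y$ preserving each
vertical line. The isotopy carries bundles to bundles and preserves $dz$, and hence $\Omega$.

Now cut $Y$ along $t'=0$. The bundle $\E$ gives a holomorphic bundle $V'$ on $\G'$ and a gluing
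map $A'$, that is, a difference equation on $\G'$ with step $h'$. Its singularities at $z_j'$ have
the same types $\mu_{ji}$. We write $A'=TA$. Up to conventions, the exchange of $\om_1$ and $h$
gives the monodromy map of \cite{kr}, and the basis $(\om_1+h,\om_2,h)$ gives the change of
periods constructed there.

The bundle $V'$ has degree zero. Indeed, Abel's theorem for $\det A'$ shows that
$h'\deg V'$ is congruent on $\G'$ to $\pm\sum\nu_{jr}z_j'=0$. Moreover, $\det V'$ and $\det A'$
depend only on $\det\E$, which is fixed. So they define a space $\M'$ of generic equations on
$\G'$, with a measure $m'$.

Before the isotopy, $V'$ is the restriction of $\E$ to a closed surface transversal to the
vertical lines, and $A'$ is the transport up to the first return to this surface. The same
surface serves for all nearby values of the parameters, including the $z_j$. Hence $(V',A')$
depends holomorphically on them. We need the following standard facts (see \cite{fmw}). In a
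holomorphic family of degree zero bundles on an elliptic curve, the bundles which are not sums
of pairwise distinct line bundles of degree zero form an analytic subset. Outside this subset
the family is locally isomorphic to $V_q$ with holomorphic $q$. The other conditions of
genericity also fail only on analytic subsets. Therefore:

\smallskip
$(*)$ \emph{in a connected holomorphic family, if the class of $TA$ is generic at one point, then
it is generic almost everywhere.}
\smallskip

\noindent
We call $T$ \emph{birational} if $TA\in\M'$ for at least one $A\in\M$.

\begin{lem}\label{ren}
We have $\la_k(TA)=\kappa\la_k(A)$. If $T$ is birational, then it is a bijection between subsets
of full measure of $\M$ and $\M'$, and $m'(TU)=\kappa^gm(U)$ for measurable $U\subset\M$.
\end{lem}

\begin{proof}
Both sets of exponents describe the transport in $\E$ along almost every vertical line. Take a
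small ball in $Y$ away from both cuts. On this ball the norms coming from $V_q$ and $V'$ are
comparable. A vertical ray starting in the ball returns to it at arbitrarily large times $t$. By
such a time it has crossed the first cut $t+O(1)$ times, and the second $t/\kappa+O(1)$ times.
This gives the first assertion.

If $T$ is birational, so is its inverse. By $(*)$ both are defined almost everywhere, and in
coordinates they are locally biholomorphic. They preserve $\Omega$. It remains to apply (\ref{vol})
and Lemma \ref{perm} on both curves.
\end{proof}

To prove birationality we let the singular points merge. The points $\e z_j$, $\e\in\C^*$, also
satisfy (\ref{hyp}). Since a constant factor in $A$ is irrelevant, we take $\rho_r=1$ in (\ref{De}).

\begin{lem}\label{bir}
For almost every $\e$, all the transformations $T$ with singular points $\e z_j$ on both curves are
defined and birational.
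\end{lem}

\begin{proof}
There are countably many bases, so we may fix one. A collision requires $\e(z_i-z_j)$ to be an
element $\la\in\La$ whose shift of $t$ is at most $C|\la|$ in absolute value. Such $\la$ form a closed
discrete subset of $\C$. After a closed discrete set of values of $\e$ is removed, the spaces $\ZZ$
form one connected family. By $(*)$ and Fubini's theorem it is enough to find one point of this
family with generic image.

Choose numbers $\zeta_{ks}$, distinct from each other and from the $z_j$, with
$\sum_s\zeta_{ks}=d_k$. Fix $q$ and $\rho$, put $w_{ks}=\e\zeta_{ks}$, $y_{ks}=\e$, and let $\e\to0$. By
(\ref{yy}) the ratios $\tilde y_{ks}/\e$ have finite limits. Formulas (\ref{De}) and (\ref{N}) now
show two things. Away from $\La_0$ the matrix $A(z)$ extends holomorphically to $\e=0$, with the
constant value $\diag(\rho_k/\rho_{k-1})$. Also, $A(\e\zeta)$ tends to a rational matrix
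$A^0(\zeta)$ with leading principal minors
\[
\rho_k\prod_s(\zeta-\zeta_{ks})\prod_j(\zeta-z_j)^{-\nu_{jk}} .
\]

For small $\e$ the singular points and the isotopy are confined to a small ball about the origin
of $Y$. So $V'$ is the restriction of $\E$ to the torus $t'=-1/2$, and this family extends to
$\e=0$. At $\e=0$ it is a sum of flat line bundles, given by characters of $\La$. As $q$ and $\rho$
vary, the ratio of two of these characters runs over almost all characters trivial on $\om_1$.
Every character of $\La$ is the product of one that is trivial on $\om_1$ and of one of the form
$\la\mapsto e^{c\la}$, and the latter define trivial bundles on $\G'$. Hence we can choose $q$ and
$\rho$ so that the summands are distinct on $\G'$. Then $V'\simeq V_{q'(\e)}$ for small $\e$.

For $z$ near $0$ the vertical segment from $t'=-1/2$ to $t'=1/2$ meets the small ball once. Thus
\[
A'(z)=P(z,\e)A(z)\hat P(z,\e),
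\]
where $P$ and $\hat P$ are holomorphic and invertible near $(0,0)$ and diagonal at $\e=0$. So the
leading principal minors of $A'(\e\zeta)$ tend to non-zero multiples of those of $A^0$. By Hurwitz's
theorem the $k$-th minor of $A'$ has zeros $\e(\zeta_{ks}+o(1))$. There are $g_k$ of them, so they
are all the points $w'_{ks}$. They are distinct from each other and from the $\e z_j$. Hence $A'$
is generic.
\end{proof}

\begin{lem}\label{small}
For every $\delta>0$ the group $\La$ has a basis with
\[
|h'|<|\om_1'|<\delta,\qquad|\om_2'/\om_1'-i|<1/2 .
\]
\end{lem}

\begin{proof}
By (\ref{dense}), $\La$ contains two $\R$-independent vectors shorter than $\delta/4$. The elements
of $\La$ in their rational span form a lattice $\La_1$, which is a direct summand:
$\La=\La_1\oplus\Z e_3$. A reduced basis $e_1,e_2$ of $\La_1$ consists of vectors shorter than
$\delta/4$. Choose an integer $N$ so that $\om_1'=e_1+Ne_2$ has length between $\delta/2$ and
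$\delta$. Choose $\om_2'\in e_3+\La_1$ within $\delta/4$ of $i\om_1'$, and put $h'=\pm e_2$.
\end{proof}

\section{Equations with large exponents}

The measure and the exponents do not change under a rescaling of $z$, so in this section
$\om_1=1$. We say that a family of curves and steps is \emph{bounded} if $\om_2$ lies in a compact
subset of the upper half-plane and $h$ lies in a bounded set. We take all the representatives $q_i$,
$w_{ks}$ in a fixed bounded set. Constants $C,c>0$ depend only on these sets and on the $\mu_{ji}$.
They depend neither on the positions $z_j$ nor on arithmetic properties of $h$.

Put
\begin{equation}\label{x}
x_I=\av{\log|\De_I|}-u(h)\sum_{i\in I}\log|B_i|,\qquad x_k=x_{\{1,\dots,k\}},\quad x_0=0 .
\end{equation}
The number $x_I$ is the exponent of the scalar equation with coefficient $\De_I$ on the bundle
$\bigotimes_{i\in I}\LL_{q_i}$. So it does not depend on the representatives $q_i$. The second term in
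(\ref{x}) is bounded, and $L_r=x_r$. Put
\[
\gamma_k=2x_k-x_{k-1}-x_{k+1},\qquad
\ell_k=\max_{s,s'}\log|y_{ks}/y_{ks'}|,\qquad \beta=\max_k(\ell_k-\gamma_k).
\]
Note that $\gamma_k\ge-\beta$. We call $\gamma_k$ and $\log|y_{ks}|$ $(s<g_k)$ the \emph{radial}
variables. The \emph{angular} variables are $q$, $w$, $\arg\rho$ and $\arg y$. The Jacobian of the map
$(\log|\rho_k|)\mapsto(\gamma_k)$ equals $r$. Hence $r!\prod g_k!\cdot m$ is the product of Lebesgue
measure in the radial variables and the uniform probability measure $\mathbb P$ in the angular ones.

Let $\Sigma\subset\G$ be the set of all points $z_j$ and $w_{ks}$. Let $\delta$ be the least of $1$ and
of the following distances on $\G$:
\begin{itemize}
\item between two of the $q_i$;
\item from $w_{ks}$ to another point of $\Sigma$;
\item from $d_k+q_k-q_{k+1}$ to a sum of $g_k$ points of $\Sigma$, repetitions allowed.
\end{itemize}
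Put $v=1-\log\delta$. Since $g_k\ge2$, each of these finitely many differences is uniformly
distributed on $\G$. Therefore
\begin{equation}\label{v}
\mathbb P(v>t)\le Ce^{-2t}.
\end{equation}

We single out the orderings of the summands for which the leading minors are largest. For a
permutation $\sigma$ put $x(\sigma)=\sum_{k<r}x_{\sigma\{1,\dots,k\}}$, and define
\[
\chi(\sigma)=\big(1+x(\sigma)-\max_{\sigma'}x(\sigma')\big)_+,\qquad
\varpi=\chi({\rm id})\Big/\sum_\sigma\chi(\sigma),
\]
where $a_+=\max(a,0)$. By Lemmas \ref{perm} and \ref{symp} all the sheets of $\ZZ_0\to\M$ carry
the same measure. So for a function $f$ on $\M$
\begin{equation}\label{part}
\int_\M f\,dm=r!\int_{\ZZ_0}f\,\varpi\,dm .
\end{equation}

\begin{lem}\label{det}
(i) The numbers $L_k$ and $x_I$, $|I|=k$, do not exceed $x_k+C(v+\beta_+)$.

(ii) If $\beta\le-Cv$, then $\varpi=1$.

(iii) If $\varpi>0$, then $\beta\le Cv$.
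\end{lem}

\begin{proof}
Let $G(z)=\log\dist(z,\La_0)+O(1)$ be the Green function of $\G$ with mean zero. A meromorphic
section $f$ of a flat unitary line bundle satisfies
\begin{equation}\label{green}
\log|f(z)|=\av{\log|f|}+\sum_{\rm zeros}G(z-\zeta)-\sum_{\rm poles}G(z-\zeta).
\end{equation}
All the sections below have a bounded number of zeros and poles. For such sections (\ref{green})
implies
\begin{equation}\label{sum}
\av{\log|f_1+f_2|}\le\max_i\av{\log|f_i|}+C .
\end{equation}
From (\ref{yy}) and (\ref{green}) we get $\log|y_{ks}\tilde y_{ks}|=-\gamma_k+O(v)$. Hence
\begin{equation}\label{maxy}
\log\max_s|y_{ks}|+\log\max_s|\tilde y_{ks}|=\ell_k-\gamma_k+O(v).
\end{equation}

Conjugate $A$ by a constant diagonal matrix so that, for each $k$, the two maxima in (\ref{maxy})
become equal. This changes none of the quantities in the lemma. Put
$p(z)=1+(-\log\dist(z,\Sigma))_+$, so that $\av p\le C$. In the period parallelogram the recursion
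(\ref{N}) gives
\begin{equation}\label{Nb}
\log|N_\pm^{kl}(z)|\le|k-l|\,\beta/2+C(v+p(z)),\qquad k\ne l .
\end{equation}
For $|J|=k$ let $H_J$ be the product of the entries of $H$ with indices in $J$. By (\ref{green}),
\begin{equation}\label{Hb}
\log|H_J(z)|\le\sum_{i\in J}(x_i-x_{i-1})+Cp(z)=x_k-\sum_ln_l\gamma_l+Cp(z).
\end{equation}
Here the integers $n_l$ lie between $0$ and $r$, and they all vanish only for $J=\{1,\dots,k\}$.
The Cauchy--Binet formula, applied to (\ref{gauss}), shows that the logarithm of the modulus of any
$k\times k$ minor of $A$ is at most $x_k+C(v+\beta_++p(z))$. Since
$L_k\le\av{\log\|\wedge^kA\|}$, this proves (i).

Let $\beta\le0$ and $I\ne\{1,\dots,k\}$. Each term of the Cauchy--Binet expansion of $\De_I$ contains
either a factor $H_J$ with $J\ne\{1,\dots,k\}$ or an off-diagonal entry of $N_\pm$. By (\ref{Nb}) and
(\ref{Hb}) we get $x_I\le x_k+\beta/2+Cv$. If $-\beta/v$ is large enough, then
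$x(\sigma)\le x({\rm id})-1$ for all $\sigma\ne{\rm id}$. This proves (ii).

Let $\varpi>0$. Comparison with the transposition $(k,k+1)$ gives
$\langle\log|\tilde\De_k/\De_k|\rangle\le C$. By (\ref{DJ}) and (\ref{sum}),
$\av{\log|n_+n_-|}\le(-\gamma_k)_++C$. On the other hand, (\ref{green}) bounds the logarithms of the
residues of $n_\pm$ by $\av{\log|n_\pm|}+Cv$. With (\ref{maxy}) this gives
\[
\ell_k-\gamma_k\le(-\gamma_k)_++Cv .
\]
It remains to show that $\gamma_k\ge-Cv$. Let $\gamma_k<0$. The function
$f=\tilde\De_k\De_k/(\De_{k-1}\De_{k+1})$ has its poles in $\Sigma$, and $\av{\log|f|}\le\gamma_k+C$.
By (\ref{DJ}) it equals $1$ at every zero of $n_+$ outside $\Sigma$. So (\ref{green}) shows that all the
zeros of $n_+$ lie within $Ce^{c\gamma_k}$ of $\Sigma$. There are $g_k$ zeros, and by Abel's theorem
their sum on $\G$ is $d_k+q_k-q_{k+1}$. Hence $\delta\le Ce^{c\gamma_k}$, as required.
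\end{proof}

The lower bound for the exponents is obtained by Herman's method \cite{he}.

\begin{lem}\label{herman}
Fix all the variables except the $\arg\rho_l$. Then the probability that $L_k<x_k-t$ is at most
$Ce^{-ct}$.
\end{lem}

\begin{proof}
For $a\in\C^r$ let $U(a)$ be the limit (\ref{L}) for the matrix $\diag(a)A$. It is a decreasing limit of
plurisubharmonic functions, and $U(a)\le k\log|a|+{\rm const}$. On the torus $|a_i|=1$ the function $U$
has the same distribution as $L_k$ has with respect to the $\arg\rho_l$.

Let $|a_1|=\dots=|a_k|=1$ and $a_{k+1}=\dots=a_r=0$. Then $\wedge^k(\diag(a)A)$ has one non-zero row, and
the diagonal entry of this row has modulus $|\De_k|$. So $U(a)\ge x_k$. By the sub-mean inequality, the
mean value $\bar U$ of $U$ over the torus is at least $x_k$.

It remains to bound $U-\bar U$. Let $f\not\equiv-\infty$ be subharmonic in $\C$, with
$f(a)\le k\log^+|a|+{\rm const}$. Its deviation from its mean over the unit circle equals
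\[
\int\big(\log|a-b|-\log^+|b|\big)\,d\nu(b),
\]
where the Riesz measure $\nu$ has mass at most $k$. The exponential of half the absolute value of the
kernel is integrable over $|a|=1$, uniformly in $b$. By Jensen's inequality the deviation has a bounded
exponential moment. Now average $U$ over $\arg a_1,\dots,\arg a_r$ in turn. This writes $U-\bar U$ as a
sum of $r$ such deviations. By H\"older's inequality the mean of $e^{c|U-\bar U|}$ is at most $C$, and
the lemma follows.
\end{proof}

Put $\tilde v=v+\max_k(x_k-L_k)_+$. By (\ref{v}) and Lemma \ref{herman},
\begin{equation}\label{tail}
\mathbb P(\tilde v>t)\le Ce^{-ct}\quad\mbox{for all values of the radial variables.}
\end{equation}
By Lemma \ref{det}, on the set $\varpi>0$ we have
\begin{equation}\label{close}
L_k=x_k+O(\tilde v),\qquad\max_{|I|=k}x_I=x_k+O(\tilde v),\qquad
\la_k-\la_{k+1}=\gamma_k+O(\tilde v).
\end{equation}
For $R=(R_1,\dots,R_{r-1})$, $R_k\ge0$, let $\M_R$ be the set where $\la_k-\la_{k+1}\le R_k$ for all $k$.
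We use the same notation for its preimage in $\ZZ_0$. Put $F(R)=\prod R_k^{g_k}/g_k!$.

\begin{lem}\label{asym}
Uniformly over a bounded family,
\begin{align}
|m(\M_R)-F(R)|&\le C(1+|R|)^{g-1},\label{as1}\\
\int_{\M_R\cap\{\tilde v>t\}}\varpi\,dm&\le C(1+|R|)^ge^{-ct}.\label{as2}
\end{align}
\end{lem}

\begin{proof}
Consider the radial function $\varphi=\max_k\max(\ell_k-\gamma_k,\ \gamma_k-R_k)$. By Lemma \ref{det} and
(\ref{close}),
\begin{equation}\label{sand}
\mathbf 1_{\{\varphi\le-C\tilde v\}}\le\varpi\,\mathbf 1_{\M_R}\le\mathbf 1_{\{\varphi\le C\tilde v\}} .
\end{equation}
In the space of the $g_k-1$ variables $\log|y_{ks}|$ the set $\ell_k\le a$ has volume $g_ka_+^{g_k-1}$.
Integrate this over $\gamma_k$. For the radial part of the measure $r!\,m$, the set $\varphi\le s$ then has volume
\[
\Pi(s)=\prod_k\frac{(R_k+2s)_+^{g_k}}{g_k!},\qquad\Pi(0)=F(R).
\]
By (\ref{part}), (\ref{tail}) and (\ref{sand}), the left hand side of (\ref{as1}) is at most
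$C\int e^{-c|s|}d\Pi(s)$. The left hand side of (\ref{as2}) is at most $C\int e^{-c\max(t,s)}d\Pi(s)$.
Both bounds follow.
\end{proof}

\section{The distribution of the exponents}

We can now prove the main result.

\begin{theo}\label{main}
Let $\La_0+\Z h$ be dense in $\C$, and let the singularities satisfy (\ref{hyp}). Then for all $R_k\ge0$
\[
m\{A\in\M:\ \la_k-\la_{k+1}\le R_k,\ \ k=1,\dots,r-1\}=\prod_{k=1}^{r-1}\frac{R_k^{g_k}}{g_k!}.
\]
In particular, $\la_1>\la_2>\dots>\la_r$ for almost every $A\in\M$.
\end{theo}

\begin{proof}
First replace $z_j$ by $\e z_j$, with $\e$ as in Lemma \ref{bir}. Call these values of $\e$ good. The bases of
Lemma \ref{small} form a bounded family, and for them $\kappa$ is arbitrarily large. By Lemma \ref{ren},
\[
m(\M_R)=\kappa^{-g}\,m'(\M'_{\kappa R}).
\]
The function $F$ is homogeneous of degree $g$. So (\ref{as1}), applied on $\G'$, gives
\[
|m(\M_R)-F(R)|\le C\kappa^{-g}(1+\kappa|R|)^{g-1}.
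\]
Letting $\kappa\to\infty$, we obtain the theorem for good $\e$.

It remains to pass to $\e=1$. For $\e$ near $1$ we identify the spaces $\ZZ_0$ by the independent
coordinates in (\ref{m}). Let $f$ be a continuous function of the gaps $\la_k-\la_{k+1}$ with compact
support. Put
\[
I(\e)=r!\int_{\ZZ_0}f\,\varpi\,dm .
\]
For good $\e$ this equals $\int f\,dF$, and we must prove the same for $\e=1$. By (\ref{as2}) and
(\ref{sand}), the contribution to $I(\e)$ from outside a large compact set of radial variables is small,
uniformly in $\e$. The rest of $\ZZ_0$ has finite measure. So, up to an arbitrarily small uniform error,
we may integrate over a compact set $K$ whose points are generic for all $\e$ close to $1$. On $K$ the
weight $\varpi$ is continuous in $\e$. Hence it is enough to find good $\e_\nu\to1$ such that
$L_k(\e_\nu)\to L_k(1)$ in $L^1(K)$ for all $k$. For $k=r$ this is clear.

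At each point of $K$ the function $L_k(\e)+C|\e|^2$ is subharmonic near $\e=1$. To see this, multiply $A$ by
$\prod_j\theta(z-\e z_j)^a$, with $a$ so large that the product is holomorphic in $(z,\e)$. The function
$\log|\theta|$ is the sum of $G$ and a real quadratic polynomial. So the $N$-th term of (\ref{L}) is the sum
of a subharmonic function of $\e$ and a quadratic polynomial whose Laplacian does not depend on $N$. The
claim follows by passing to the decreasing limit. The functions $L_k$ are also uniformly bounded on $K$,
since $kL_r/r\le L_k\le\av{\log\|\wedge^kA\|}$.

Thus $U(\e)=\int_K\sum_kL_k(\e)\,dm$ is subharmonic up to a smooth term. Almost all $\e$ are good. The
sub-mean inequality over discs and upper semicontinuity give good $\e_\nu\to1$ with $U(\e_\nu)\to U(1)$.
By upper semicontinuity and dominated convergence, the positive parts of $L_k(\e_\nu)-L_k(1)$ tend to zero in
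$L^1(K)$. Since $U(\e_\nu)\to U(1)$, so do the negative parts. The theorem is proved.
\end{proof}

\begin{cor}
Let $D$ be an effective divisor of degree at least $2$ on $\G$, and let $h$ satisfy (\ref{dense}). For
Lebesgue almost every $q$, and almost every endomorphism $A$ of $V_q$ with poles bounded by $D$, equation
(\ref{eq}) has $r$ distinct Lyapunov exponents.
\end{cor}

\begin{proof}
Require that the leading coefficients of $A$ at the points of $D$ be invertible, that $\det A$ have simple
zeros, and that $A$ be generic. By Lemma \ref{chart} such matrices exist, so these conditions fail only on a
proper analytic subset. Where they hold, (\ref{hyp}) is satisfied with $g_k=k\deg D$. By the same lemma,
$\det A$ and $(q,w,\rho,y)$, with $y$ not normalized, are local coordinates there. Apply Theorem \ref{main}
and Fubini's theorem.
\end{proof}

The same estimates express the exponents of an individual equation through its transforms.

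\begin{theo}\label{ind}
Let $T_\nu$, $\nu=2,3,\dots$, be birational transformations of $\M$ whose bases form a bounded family, with
$\kappa_\nu\ge1$. Then for almost every $A\in\M$
\[
\max_{|I|=k}x_I(T_\nu A)=\kappa_\nu\big(\la_1(A)+\dots+\la_k(A)\big)+O(\log\nu).
\]
\end{theo}

\begin{proof}
Fix $R$. By Lemma \ref{ren}, (\ref{part}), (\ref{close}) and (\ref{as2}), the set of $A\in\M_R$ for which the
error exceeds $t$ has measure at most
\[
C\kappa_\nu^{-g}(1+\kappa_\nu|R|)^ge^{-ct}\le C(1+|R|)^ge^{-ct}.
\]
Take $t=2c^{-1}\log\nu$ and apply the Borel--Cantelli lemma.
\end{proof}

For good $\e$ we can take the bases of Lemma \ref{small} with $\kappa_\nu\ge2^\nu$. Then the sums
$\la_1+\dots+\la_k$ are limits, with an exponentially small error, of rescaled logarithmic means of the
principal minors of the renormalized equations. At the other extreme, keep the basis and shift the
points $z_j$ by multiples of $h$. This gives the discrete isomonodromy transformations of \cite{kr}, for
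which $\kappa=1$. The exponents are their first integrals. Along any sequence of them which are birational,
Theorem \ref{ind} shows that for almost every initial equation the quantities $e^{x_I}$ grow at most
polynomially.

\medskip\noindent
{\bf Remark.} Theorem \ref{main} concerns the generic equations of Section 2. We have not treated the
cases excluded by (\ref{hyp}). Nor have we described the null set on which some of the exponents coincide.

\end{document}
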